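\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,latexsym}

\newcommand{\proofbegin}{\noindent{\it Proof.\,\,}}
\newcommand{\proofend}{\hfill$\Box$\bigskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ac}{\mathrm{ac}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Discontinuous dependence on initial data and nonuniqueness\\
for compressible gas dynamics below $H^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Euler equations of gas dynamics in two space dimensions are locally well posed in $H^s$ for $s>2$. We prove that for $1<s<2$ the classical solution map has no continuous extension to any open subset of $H^s(\T^2)$, even as a map into distributions. Hence no admissibility criterion can restore well-posedness there. More precisely, each datum in a dense set gives rise to a continuum of shock-free solutions. These are continuous in time with values in $W^{1,q}$ for every finite $q$, and each is a strong limit of smooth solutions. In particular, the Lipschitz hypothesis in weak--strong uniqueness cannot be replaced by any H\"older condition of exponent less than one. The main tool is a lifespan estimate that does not involve the maximum of the vorticity.
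\end{abstract}

A polytropic gas without viscosity or heat conduction is governed by
\begin{equation}\label{euler}
\begin{split}
\rho_t+\dv(\rho u)&=0\\
(\rho u)_t+\dv(\rho u\otimes u)+\nabla p&=0\\
(\rho E)_t+\dv(\rho E u+pu)&=0\,,
\end{split}
\end{equation}
where $E=\frac12|u|^2+\frac{p}{(\gamma-1)\rho}$ and $\gamma>1$. We work on $\T^2=(\R/2\pi\mathbb Z)^2$. The unknown $U=(\rho,u,p)$ takes values in $\mathcal G=\{\rho>0,\ p>0\}$.

For $s>2$, data in $H^s$ determine a unique local solution, which depends continuously on them \cite{Kato,Majda}. Keyfitz and T\i\u{g}lay \cite{KT} showed that this dependence is not uniformly continuous; see \cite{HKT} for the plane. As they observe, their result concerns classical solutions and leaves the theory of weak solutions untouched. In one space dimension, the classical solution map extends to an $L^1$-continuous semigroup on data of small total variation \cite{Bressan}. A basic question is whether some continuous extension to rough data exists in two dimensions.

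The known negative results do not decide this. The failure of $BV$ estimates \cite{Rauch} and instantaneous shock formation in $H^{7/4}$ \cite{ACY} are compatible with continuous dependence in a weaker norm. Convex integration produces nonunique entropy solutions \cite{DS,CDK}, also for dense sets of data \cite{CVY,BM}. In three dimensions it produces entropy solutions with a small H\"older exponent \cite{GK}, and reaches every exponent below $1/3$ if the entropy inequality is dropped \cite{MQ}. But those solutions are not obtained as limits of classical ones, so a more selective criterion might discard them. Numerical evidence for nonuniqueness of a more robust kind is given in \cite{Elling,BJL}.

We answer the question in the negative.

\begin{theorem}[Nonuniqueness of Limits of Smooth Solutions]\label{main}
There is a set $\mathcal B\subset\bigcap_{s<2}H^s$, dense in $H^s(\T^2;\mathcal G)$ for every $1<s<2$, with the following property. For each $U_0\in\mathcal B$ there are $T>0$ and a family of solutions of \eqref{euler} on $[0,T]$, all with initial value $U_0$, such that:
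\begin{itemize}
\item[(a)] Each member $U$ belongs to $C([0,T];W^{1,q}(\T^2;\mathcal G))$ for every $q<\infty$. Its density and pressure belong to $C([0,T];C^1)$.
\item[(b)] For each member $U$ there are $C^\infty$ solutions $U^n$ of \eqref{euler} on $[0,T]$ such that $U^n(0)\to U_0$ in $H^s$ for every $s<2$, and $U^n\to U$ in $C([0,T];W^{1,q})$ for every $q<\infty$.
\item[(c)] For every $T'\in(0,T]$, the family contains a continuum of solutions that are distinct on $[0,T']$.
\end{itemize}
Every constant state with $u=0$ is a limit of steady flows belonging to $\mathcal B$. The same statements hold for the isentropic system.
\end{theorem}

\begin{corollary}[No Continuous Solution Map]\label{nomap}
Let $1<s<2$ and $T>0$, and let $\mathcal O\subset H^s(\T^2;\mathcal G)$ be open and nonempty. There is no continuous map $S:\mathcal O\to\mathcal D'(\T^2\times(0,T))$ such that, for every smooth $U_0\in\mathcal O$, $S(U_0)$ agrees with the classical solution as long as the latter exists.
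\end{corollary}

The ranges $s<2$ and $q<\infty$ are the natural ones. A solution that is Lipschitz \cite{Daf,DiP}, or bounded in $H^2$, is unique and stable; see Section \ref{meaning}. Well-posedness for $s>7/4$ is known under additional regularity of the vorticity \cite{Zhang}, and the corollary shows that some such assumption is necessary.

The mechanism is a cascade of instabilities from small scales to large ones. For the incompressible Euler equations, following Vishik's work on the forced problem \cite{Vishik}, cascades were recently used to prove nonuniqueness by Choi \cite{Choi}, Coiculescu \cite{Coi}, and Hou, Qin, Song and Zhang \cite{HQSZ1,HQSZ2}. The configuration used here is a smooth version of the one in \cite{HQSZ2}. That paper has the two-layer vortex, the symmetric pairs, the alternating orientation, and the transfer through the quadrupole moment at nearly equal growth rates. Its analysis is by contour dynamics of patches. We give a different argument, in the energy space, which applies to smooth vortices and tolerates sound waves.

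The main new difficulty for a gas is existence. The small vortices leave equilibrium almost at once, and we know little about their later motion. They emit sound, and their vorticity tends to infinity as their size tends to zero. Classical theory therefore gives a lifespan that shrinks to zero as more vortices are added. Theorem \ref{life} gives a uniform lifespan. Its proof propagates material derivatives of all orders, as Gamblin \cite{Gamblin} and Sueur \cite{Sueur} did for incompressible flow. There the estimates are elliptic. Here they are hyperbolic, and they close because of a cancellation in the terms of highest order.

Section \ref{background} constructs the basic vortex and proves the lifespan estimate. Section \ref{discont} constructs the smooth solutions and proves the cascade estimate, Theorem \ref{cascade}. The main results follow in Section \ref{mainproof}, and Section \ref{conc} discusses their scope.

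\section{Instability and Lifespan}\label{background}

We write $\|\cdot\|_q$ for the $L^q$ norm, $y^\perp=(-y_2,y_1)$, and $K(y)=y^\perp/(2\pi|y|^2)$ for the Biot--Savart kernel. Let $\PP$ be the orthogonal projection onto the space $\mathcal H$ of divergence-free fields in $L^2(\R^2)$. Then $K*\dv g=\PP(g^\perp)$ for compactly supported $g$. We put $\zeta=y_1+iy_2=re^{i\varphi}$.

\subsection{An Unstable Vortex}

For a circular flow $V=\Omega(r)y^\perp$ with vorticity $W$, the linearized incompressible Euler operator on $\mathcal H$ is
\[
\LL v=-\PP\big((\curl v)V^\perp+Wv^\perp\big)\,.
\]
As in \cite{CFMS}, we obtain an unstable vortex by smoothing a piecewise constant one.

\begin{lemma}[Unstable Vortex]\label{vortex}
There are a smooth circular flow $V$ supported in $\{r<1\}$, a number $\lambda$ with $\re\lambda=1$, an eigenfunction $\LL\phi=\lambda\phi$, and a bounded linear functional $\Pi$ on the complexification of $\mathcal H$, with the following properties. The function $\curl\phi\in C_c^\infty$ has angular dependence $e^{-2i\varphi}$, and $\Pi$ annihilates all other angular modes. For real $v\in\mathcal H$ and $\tau\ge0$,
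\begin{equation}\label{semigroup}
\Pi(e^{\tau\LL}v)=e^{\lambda\tau}\Pi(v)\,,\qquad
\big\|e^{\tau\LL}v-\re\big(e^{\lambda\tau}\Pi(v)\phi\big)\big\|_2\le Ce^{\tau/2}\|v\|_2\,.
\end{equation}
Moreover,
\begin{equation}\label{nondeg}
\int\zeta^2\curl\phi\,dy=1\,,\qquad c_*:=\frac3{8\pi}\,\Pi\,\PP\big(W\nabla\bar\zeta^{\,2}\big)\ne0\,.
\end{equation}
\end{lemma}

\proofbegin
The first term of $\LL$ generates the group that transports vorticity along $V$. The gradient of the flow of $V$ grows at most linearly, so this group has norm $O(1+|\tau|)$ on $\mathcal H$. The second term equals $-K*(v\cdot\nabla W)$ and is compact. Hence the essential growth bound of $e^{\tau\LL}$ is at most zero. For each $\epsilon>0$, the spectrum in $\{\re\lambda\ge\epsilon\}$ therefore consists of finitely many eigenvalues of finite multiplicity, and the group is $O(e^{\epsilon\tau})$ on the complementary spectral subspace \cite[IV.2.11, IV.2.12, V.3.1]{EN}. It remains to locate the eigenvalues.

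The operator vanishes on the radial mode, and opposite modes are conjugate. So let $\curl v=g(r)e^{-in\varphi}$ with $n\ge1$, and let $\psi(r)e^{-in\varphi}$ be the stream function. Then $\LL$ sends $g$ to $in(\Omega g-W'\psi/r)$. By induction along a Jordan chain, a generalized eigenfunction with $\re\lambda\ne0$ has the form $g=W'\xi/r$ with $\xi$ smooth for $r>0$. On such functions $\LL$ acts as $in\mathcal M_n$, where
\[
\mathcal M_n\xi(r)=\Omega(r)\xi(r)+\frac1{2n}\int_0^\infty\Big(\frac{\min(r,r')}{\max(r,r')}\Big)^n\xi(r')\,dW(r')\,,\qquad \xi\in L^2(|dW|)\,.
\]
The operator $\mathcal M_n$ is real, and symmetric for the bilinear form $\int\xi\tilde\xi\,dW$.

Take $r_2=1/2$, $r_1=r_2/\sqrt3$ and
\[
W(r)=H\Big(\frac{r/r_1-1}{\epsilon}\Big)-\frac13H\Big(\frac{r/r_2-1}{\epsilon}\Big)\,,
\]
where $H$ is smooth and nonincreasing, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$. Then $\int W\,dy=0$, so $V$ is supported in $\{r<1\}$ for small $\epsilon$. The measure $dW$ is carried by two layers, on which it has opposite signs. On these layers $\Omega=1/3+O(\epsilon)$ and $\Omega=O(\epsilon)$ respectively.

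Suppose $\mathcal M_n\xi=\mu\xi$ with $\mu$ not real. Then $\int|\xi|^2dW=0$, so each layer carries half of $\|\xi\|^2$. On one of the layers $|\mu-\Omega|\ge1/10$, whereas $\|(\mu-\Omega)\xi\|\le\frac2{3n}\|\xi\|$. Hence $n\le10$.

Parametrize both layers by $[-1,1]$, with the fixed measure $|dH|$. As $\epsilon\to0$, each $\mathcal M_n$ converges in operator norm. On functions with mean zero on each layer, the limit has spectrum $\{0,1/3\}$. On functions constant on each layer, it is $1/(2n)$ times the matrix
\[
\begin{pmatrix}2n/3-1&3^{-1-n/2}\\-3^{-n/2}&1/3\end{pmatrix},\qquad\text{with discriminant }\ \tfrac49\big((n-2)^2-3^{1-n}\big)\,.
\]
The discriminant is negative only for $n=2$. Thus, for small $\epsilon$, $\LL$ has one simple eigenvalue $\lambda$ in the mode $e^{-2i\varphi}$ whose real part stays positive as $\epsilon\to0$, together with its conjugate in the opposite mode. The real parts of all other unstable eigenvalues tend to zero.

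The eigenvector $\xi$ converges to an eigenvector $(\xi_1,\xi_2)$ of the matrix, and $\int r^2\xi\,dW\to r_1^2(\xi_2-\xi_1)$. This limit is not zero, since the matrix is real and the eigenvalue is not. Both quantities in \eqref{nondeg} are nonzero multiples of $\int r^2\xi\,dW$. For the first this is immediate. For the second, $\curl(W\nabla\bar\zeta^2)$ corresponds to $\tilde\xi=-2ir^2$, and by symmetry the left eigenvector of $\mathcal M_2$ is $\tilde\xi\mapsto\int\xi\tilde\xi\,dW$.

Finally, fix $\epsilon$, multiply $V$ by a constant so that $\re\lambda=1$, and normalize $\phi$. Define $\Pi$ so that the spectral projection in the mode $e^{-2i\varphi}$ is $\frac12\Pi(\cdot)\phi$.
\proofend

\subsection{Symmetrized System and Material Derivatives}

Until Section \ref{mainproof} we consider isentropic flows with $p=\rho^\gamma/\gamma$. Smooth flows of this kind solve \eqref{euler}. Let $c=\rho^{(\gamma-1)/2}$ be the sound speed, $\sigma=2(c-1)/(\gamma-1)$, and $D=\partial_t+u\cdot\nabla$. We include a body force $f$, whose only use will be to prepare initial data. The equations take the symmetric form
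\begin{equation}\label{sym}
D\sigma+c\dv u=0\,,\qquad Du+c\nabla\sigma=f\,,
\end{equation}
and the vorticity $\omega=\curl u$ satisfies
\begin{equation}\label{vort}
D\omega+\omega\dv u=\curl f\,.
\end{equation}

In the rest of this section $g_n$ stands for $D^ng$. Put $\Phi=(\sigma,u,f)$, and for $n\ge1$ define, pointwise,
\[
Y_n=\max\Big\{|D^n\Phi|,\ \max_{i+j=n-1}|D^i\nabla D^j\Phi|\Big\}\,,
\]
\[
B_n=\sum_{l=1}^{n-1}\binom nlY_lY_{n-l}\,,\qquad B_n'=\sum_{l=2}^{n-1}\binom{n+1}lY_lY_{n+1-l}\,.
\]
Since $D\partial_i=\partial_iD-\partial_iu^j\partial_j$, Leibniz' rule gives
\begin{equation}\label{reorder}
|D^i\nabla D^j\Phi-\nabla\Phi_{n-1}|\le CnB_n\qquad(i+j=n-1)\,.
\end{equation}
Applying $D^{n-1}$ to \eqref{sym} and $D^{n-2}$ to \eqref{vort}, we obtain
\begin{equation}\label{divcurl}
\begin{gathered}
|c\dv u_{n-1}+\sigma_n|+|c\nabla\sigma_{n-1}+u_n-f_{n-1}|\le CnB_n\qquad(n\ge1)\,,\\
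|\curl u_{n-1}-\curl f_{n-2}|\le Cn(B_n+B_{n-1})\qquad(n\ge2)\,.
\end{gathered}
\end{equation}
We also need the leading terms of the commutator. Let $g$ be a component of $\Phi$ and $n\ge2$. Expanding $[D^n,\partial_i]g=-\sum_{l<n}D^l(\partial_iu^j\,\partial_jg_{n-1-l})$ and using \eqref{reorder}, we find
\begin{equation}\label{leading}
D^n\partial_ig=\partial_ig_n-n\,\partial_iu^j\,\partial_jg_{n-1}-\partial_iu^j_{n-1}\,\partial_jg+O\big(nB_n'+n^2Y_1B_n\big)\,.
\end{equation}

\subsection{A Lifespan Independent of the Maximum Vorticity}

\begin{theorem}[Lifespan Estimate]\label{life}
For each $a\ge1$ there is $\eps_0=\eps_0(a,\gamma)>0$ with the following property. Let $0<\eps\le\eps_0$ and $T\le1$. Let $\Phi$ be a smooth solution of \eqref{sym} on $\T^2\times[0,T]$ with $3/4\le c(0)\le3/2$ and
\begin{equation}\label{hyp}
\|Y_n(0)\|_q\le\eps q^{an}e^{n^2}\quad(n\ge1,\ 2\le q<\infty)\,,\qquad
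\sup_t\|f_n(t)\|_{W^{1,\infty}}\le\eps e^{n^2}\quad(n\ge0)\,.
\end{equation}
Then on $[0,T]$ we have $1/2\le c\le2$ and, for $2\le q<\infty$,
\begin{equation}\label{apriori}
\|\nabla u\|_q+\|\dv u\|_{W^{1,q}}+\|\nabla\sigma\|_{W^{1,q}}\le C(a,\gamma,q)\,\eps\,.
\end{equation}
\end{theorem}

\proofbegin
Constants in this proof depend only on $a$ and $\gamma$. Set
\[
b=a+2\,,\qquad\Gamma=100b\,,\qquad M_x=M_x(t)=e^{(\Gamma+t)x^2}\,.
\]
Since the solution is smooth, we can fix an integer $n_*\ge4$ with $\sup|\nabla u|\le\eps n_*$. No constant will depend on $n_*$. Let $Z(t)$ be the least number $Z\ge\eps$ such that, at all times in $[0,t]$,
\begin{equation}\label{Zdef}
\|Y_n\|_2\le ZM_n\quad(n\le n_*)\,,\qquad
\|Y_n\|_q\le Zq^{bn-1}M_{n+1-2/q}\quad(n<n_*,\ 2\le q<\infty)\,.
\end{equation}
The function $Z$ is continuous, and $Z(0)=\eps$. We argue on an interval where $Z\le1$ and $1/2\le c\le2$. The embedding $W^{1,4}\subset L^\infty$ and \eqref{sym} give
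\begin{equation}\label{bounded}
|D\sigma|+|Du|+|\dv u|+|\nabla\sigma|\le CZ\,.
\end{equation}
Then \eqref{vort} gives $\|\omega\|_q\le C\eps q^a$.

\medskip\noindent{\it Step 1: products.}
If $0\le x,y\le z-\frac12$ and $x+y\le z+2$, then $x^2+y^2\le(z-\frac12)^2+(\frac52)^2$ by convexity. Hence $M_xM_y\le Ce^{-\Gamma z}M_z$. Estimating both factors of each product in $L^{2q}$, we get
\begin{equation}\label{P1}
\|B_n\|_q\le CZ^2q^{bn-2}e^{-3\Gamma n/4}M_{n+1-2/q}\qquad(n\le n_*)\,.
\end{equation}
In $B_n'$ we estimate both factors in $L^4$. We also use $\|Y_1B_n\|_2\le\|Y_1\|_{12}\|B_n\|_{12/5}$ and $M_{n+1/6}\le Ce^{(\Gamma+1)n/3}M_n$. This gives
\begin{equation}\label{P2}
\|B_n\|_2+\|B_n'\|_2+\|Y_1B_n\|_2\le CZ^2e^{-n}M_n\qquad(n\le n_*)\,.
\end{equation}
For $2\le n<n_*$, the bound $(4^{bn}M_{n+1/2}/M_n)^{2/n}\le C$ yields
\begin{equation}\label{P3}
\|Y_1Y_n\|_2\le\|Y_1\|_{2n}\|Y_n\|_2^{1-2/n}\|Y_n\|_4^{2/n}\le Cn^{b-1}Z^2M_n\,.
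\end{equation}

\medskip\noindent{\it Step 2: elliptic estimates.}
Let $\mathcal E(t)$ be the maximum of $\|(\sigma_n,u_n)\|_2/M_n$ over $1\le n\le n_*$ and times in $[0,t]$. The Calder\'on--Zygmund inequality $\|\nabla g\|_q\le Cq(\|\dv g\|_q+\|\curl g\|_q)$, with \eqref{reorder} and \eqref{divcurl}, gives
\[
\|Y_n\|_q\le Cq\big(\|(\sigma_n,u_n)\|_q+\eps M_n+n\|B_n+B_{n-1}\|_q\big)\qquad(n\ge2)\,.
\]
For $n=1$ the last term is replaced by $\eps q^a$. Taking $q=2$, we obtain $\|Y_n\|_2\le C(\mathcal E+\eps+Z^2)M_n$ for $n\le n_*$. For general $q$ and $n<n_*$, insert this bound in the Gagliardo--Nirenberg inequality
\[
\|(\sigma_n,u_n)\|_q\le Cq\|Y_n\|_2^{2/q}\big(\|Y_n\|_2+\|Y_{n+1}\|_2\big)^{1-2/q}\,.
\]
Since $M_n^{2/q}M_{n+1}^{1-2/q}\le CM_{n+1-2/q}$, we conclude from \eqref{P1} that
\begin{equation}\label{ZE}
Z\le C(\mathcal E+\eps+Z^2)\,.
\end{equation}

\medskip\noindent{\it Step 3: energy estimates.}
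Applying $D^n$ to \eqref{sym} gives
\begin{equation}\label{nth}
D\sigma_n+c\dv u_n=F\,,\qquad Du_n+c\nabla\sigma_n=G\,.
\end{equation}
For $n=1$ we have $\|(F,G)\|_2\le C(Z^2+\eps)$. For $2\le n\le n_*$, by \eqref{leading}, \eqref{divcurl}, \eqref{bounded} and \eqref{P2},
\[
F=(n+1)\,c\,\partial_iu^j\partial_ju^i_{n-1}+F'\,,\qquad G^i=-n\,\partial_iu^ju_n^j+G'^i\,,\qquad
\|(F',G')\|_2\le C(nZ^2+\eps)M_n\,.
\]
The displayed terms contain the full gradient $\nabla u$, for which we have no uniform pointwise bound. We split $u=u^\flat+v$ as follows.

If $n=n_*$, take $v=0$. If $n<n_*$, take $u^\flat=J*u$, where $J$ is a mollifier of width $n^{-2b}$. In both cases
\begin{equation}\label{split}
|\nabla u^\flat|\le CnZ\,,\qquad|v|\le Cn^{-b}Z\,,\qquad|\dv v|+|Dv|\le CZ\,.
\end{equation}
For $n=n_*$ this is the choice of $n_*$. For $n<n_*$, the first two bounds follow from $\|\nabla u\|_{4b}+\|\nabla u\|_4\le CZ$. The third follows from \eqref{bounded} and the identity
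\[
Du^\flat=J*Du+\int J(x-x')\big(u(x)-u(x')\big)\cdot\nabla u(x')\,dx'\,,
\]
in which the integral is at most $C\|\nabla u\|_4^2$. The energy identity for \eqref{nth} now reads
\begin{equation}\label{energy}
\frac12\frac d{dt}\|(\sigma_n,u_n)\|_2^2=(n+1)I_1-nI_2+O\big((n^2Z^3+\eps Z)M_n^2\big)\,,
\end{equation}
where
\[
I_1=\int c\,\sigma_n\,\partial_iv^j\partial_ju^i_{n-1}\,,\qquad I_2=\int u_n^iu_n^j\,\partial_iv^j\,.
\]
For $n=1$ and $n=n_*$, \eqref{energy} holds without $I_1$ and $I_2$.

\medskip\noindent{\it Step 4: the cancellation.}
Let $2\le n<n_*$. Write $I\approx I'$ if
\[
I-I'=\frac d{dt}O\big(n^{-b}Z^3M_n^2\big)+O\big(nZ^3M_n^2\big)\,.
\]
We claim that $I_1\approx I_2\approx0$. By \eqref{divcurl}, \eqref{P2} and \eqref{P3}, the functions $F$, $G$, $\curl u_n$ and $Y_1Y_n$ have $L^2$ norm at most $Cn^{b+1}ZM_n$. So the integral of $|v|Y_n$ times the modulus of any one of them is $\approx0$. We use this fact with \eqref{bounded}, \eqref{nth}, \eqref{split} and $\int Dg=\frac d{dt}\int g-\int g\dv u$. First,
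\begin{align*}
I_0:=\int(v\cdot u_n)\dv u_n&\approx-\int c^{-1}(v\cdot u_n)D\sigma_n\approx\int c^{-1}\sigma_n\,v\cdot Du_n\\
&\approx-\int\sigma_n\,v\cdot\nabla\sigma_n=\frac12\int\sigma_n^2\dv v\approx0\,.
\end{align*}
Next, $u_n\cdot\nabla u_n=\frac12\nabla|u_n|^2+(\curl u_n)u_n^\perp$, so an integration by parts gives
\[
I_2=-I_0+\frac12\int|u_n|^2\dv v-\int(v\cdot u_n^\perp)\curl u_n\approx0\,.
\]
Finally, let $P=v\cdot\nabla u_{n-1}-v\dv u_{n-1}$. Then
\begin{gather*}
\dv P=\partial_iv^j\partial_ju^i_{n-1}-\dv v\,\dv u_{n-1}\,,\\
DP=v\cdot\nabla u_n-v\dv u_n+O(ZY_n+|v|Y_1Y_n)\,.
\end{gather*}
Therefore
\[
I_1\approx-\int c\nabla\sigma_n\cdot P\approx\int Du_n\cdot P\approx-\int u_n\cdot DP\approx\frac12\int|u_n|^2\dv v+I_0\approx0\,.
\]

Now integrate \eqref{energy}, using $\int_0^tn^2M_n^2\,dt'\le M_n^2$. We get $\mathcal E^2\le C(\eps Z+Z^3)$. With \eqref{ZE}, this gives $Z\le C(\eps+Z^{3/2})$. For small $\eps_0$, continuity implies $Z\le C\eps$, and \eqref{bounded} keeps $c$ strictly between $1/2$ and $2$. The bounds thus hold on all of $[0,T]$. Since $\dv u=-\sigma_1/c$ and $\nabla\sigma=(f-u_1)/c$, the cases $n=1,2$ of \eqref{Zdef} give \eqref{apriori}.
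\proofend

\section{Discontinuous Dependence}\label{discont}

We now build a steady flow from infinitely many vortices. We show that a disturbance of a very small vortex reaches each larger one within a time that does not depend on where it started.

\subsection{Approximating Solutions}

There are two parameters. First $\eta>0$ is chosen small, and then the integer $k_0$ is chosen large. For $k\ge k_0$ put
\begin{gather*}
\Lambda_k=(1+\eta)^k\,,\qquad L_k=(1+\eta^2)^k\,,\qquad\ell_k=e^{-L_k}\,,\qquad d_k=\Lambda_k^2\ell_k\,,\qquad x_k=(d_k,0)\,,\\
\theta_k=\frac{\ell_{k+1}}{\ell_k}=\ell_k^{\eta^2}\,,\qquad\kappa_k=(1+\eta)\frac{\theta_k^4}{\Lambda_k^8}\,,\qquad T_k=\frac{6\eta L_k}{\Lambda_k}\,.
\end{gather*}
In this section $C$ is independent of $\eta$, $k_0$ and all indices. The symbol $o(1)$ denotes a quantity that tends to zero as $k_0\to\infty$ with $\eta$ fixed, uniformly in the indices. Examples are $L_k/\Lambda_k$, the sum $\sum_{k\ge k_0}\Lambda_k^{-1}$, and the product of any fixed power of $\Lambda_k$ with any fixed positive power of $\theta_k$.

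\emph{Level} $k$ consists of two vortices of radius $\ell_k$, centered at $\pm x_k$. With $y=(x\mp x_k)/\ell_k$, they are given by
\[
\bar u=(-1)^k\Lambda_k\ell_kV(y)\,,\qquad\bar c^{\,2}=1-(\gamma-1)\Lambda_k^2\ell_k^2\int_{|y|}^\infty\Omega(r)^2r\,dr\,.
\]
The pressure gradient balances the centripetal acceleration, so each vortex is a steady solution. Outside these disjoint discs we take the rest state $U_*$, with $\rho=1$ and $u=0$. Let $\bar U$ be the flow containing all levels $k\ge k_0$, and $\bar U^N$ the smooth steady flow containing the levels $k_0\le k\le N$. The $H^s$ norm of level $k$ is at most $C\Lambda_k\ell_k^{2-s}$. Thus, for $0\le s<2$,
\begin{equation}\label{data}
\|\bar U-U_*\|_{H^s}=o(1)\,,\qquad\lim_{N\to\infty}\|\bar U^N-\bar U\|_{H^s}=0\,.
\end{equation}

An arbitrary perturbation of level $N$ would emit sound of frequency $1/\ell_N$ and violate \eqref{hyp}. We therefore produce the perturbation by a force that moves with the gas. Let $N>k_0$ be even, $h=h_N=\Lambda_N^{-2}$, and $\varsigma\in[0,1]$. Fix $\chi\in C_c^\infty(0,1)$ with $\chi\ge0$, $\int\chi=1$ and $|\chi^{(n)}|\le C^{n+1}n!^2$. We solve \eqref{sym} with initial value $\bar U^N$ and
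\begin{equation}\label{force}
f=h^{-1}\chi(t/h)\,g\,,\qquad Dg=0\,.
\end{equation}
Here $g(0)$ is odd, is supported in the two discs of level $N$, and near $x_N$ equals
\[
\varsigma\,\kappa_N\Lambda_N\ell_N\,g_*(y)\,,\qquad g_*=W\nabla\re\zeta^2\,.
\]
The force vanishes for $t\ge h$. By uniqueness, $u$ is odd in $x$, and $\sigma$ and $\omega$ are even.

\begin{lemma}[Existence]\label{exist}
The solution is smooth on $\T^2\times[0,1]$ and satisfies \eqref{apriori} with $\eps=o(1)$. Moreover $\|U(h)-\bar U^N\|_{H^2}\le C\Lambda_N\kappa_N$.
\end{lemma}

\proofbegin
Drop the index $N$. In the variables $x/\ell$ and $\tau=\Lambda t$, the function $\Psi=(\sigma-\bar\sigma^N,u-\bar u^N,g)/(\Lambda\ell)$ solves a symmetric hyperbolic system whose coefficients are affine in $\Psi$. In these variables, the derivatives of orders one to four of $(\bar\sigma^N,\bar u^N)/(\Lambda\ell)$ are bounded by $C$. Only derivatives of the principal coefficients enter the $H^3$ energy estimate, so
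\[
\frac d{d\tau}\|\Psi\|_{H^3}\le C\big(1+\|\Psi\|_{H^3}+(\Lambda h)^{-1}\chi(t/h)\big)\|\Psi\|_{H^3}\,.
\]
Hence the solution exists for $t\le h$, with $\|\Psi\|_{H^3}\le C\kappa$. Scaling back gives the $H^2$ bound. For later use, let $\tilde g(y)$ be the part of $g/(\Lambda\ell)$ near $x_N$. It is transported by a bounded rescaled velocity, so
\begin{equation}\label{gtilde}
\|\tilde g\|_{H^1}\le C\kappa\,,\qquad\|\tilde g-\varsigma\kappa g_*\|_2\le C\kappa/\Lambda\qquad(t\le h)\,.
\end{equation}

We check \eqref{hyp}, with $a$ defined by $\Lambda_k=L_k^{a-1}$. First,
\[
\|D^nf\|_{W^{1,\infty}}\le C^{n+1}n!^2\Lambda^{2n+3}\kappa=o(1)\,e^{n^2}\,,
\]
because $\Lambda^{2n}\le\exp(n^2/2+2\log^2\Lambda)$ and $\log^2\Lambda=o(1)L$. Next, near $t=0$ the flow is steady, and on a vortex of level $k$ we have $D=\pm\Lambda_k\Omega\partial_\varphi$. There the components of $D^j\Phi$ and $\nabla D^j\Phi$ are trigonometric polynomials in $\varphi$ of degree at most two. Hence $Y_n(0)\le(C\Lambda_k)^n$ on level $k$. Since $L^{an}e^{-2L/q}\le(anq)^{an}$ for all $L>0$,
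\[
\|Y_n(0)\|_q\le\sum_{k\ge k_0}(C\Lambda_k)^n\ell_k^{2/q}\le(Canq)^{an}\sum_{k\ge k_0}L_k^{-1}=o(1)\,q^{an}e^{n^2}\,.
\]

Theorem \ref{life} therefore applies as long as the solution is smooth and $t\le1$. It bounds $c^{\pm1}$, $\nabla\sigma$ and $\dv u$. By \eqref{vort}, $|\omega|\le C\Lambda_N$. The logarithmic inequality of \cite{BKM} then gives $\|\nabla u\|_\infty\le C_N\log(e+\|u\|_{H^3})$, and the $H^3$ energy estimate for \eqref{sym} excludes breakdown on $[h,1]$.
\proofend

Since $u$ is odd, \eqref{apriori} gives $\|u\|_\infty=o(1)$. So $\omega$ stays supported in $\{|x|<1/4\}$, and we regard it as a function on $\R^2$. On $\{|x|<1\}$ we define the \emph{acoustic velocity} $u^\ac=u-K*\omega$.

We have $\omega=\sum_j\omega_j$, where $\omega_j$ is carried by the particles that start in level $j$. By \eqref{vort}, $|\omega_j|\le C\Lambda_j$, these particles occupy an area at most $C\ell_j^2$, and each of the two vortices keeps total vorticity zero.

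\begin{lemma}[Acoustic Estimate]\label{acoustic}
For $t\le1$, $\omega_j$ is supported within distance $d_j/20$ of $\{x_j,-x_j\}$. For $k_0\le k\le N$ and $t\le T_k$,
\begin{equation}\label{acest}
\sup_{|x|\le1/2}|\nabla u^\ac|\le C\ell_k^{1/5}\,.
\end{equation}
\end{lemma}

\proofbegin
Let $\tilde u$ be a periodic field whose curl is supported in $\{|x|<1/4\}$. Let $\psi$ be a cutoff equal to $1$ on $\{|x|\le2\}$ and supported in $\{|x|<3\}$. Then $K*\curl\tilde u=\PP(\psi\tilde u)-K*(\nabla^\perp\psi\cdot\tilde u)$, and hence
\begin{equation}\label{L2loc}
\|\tilde u-K*\curl\tilde u\|_{L^2(|x|<1)}\le C\|\tilde u\|_2\,.
\end{equation}
We have $\curl u^\ac=0$ and $\dv u^\ac=\dv u$. So \eqref{apriori}, \eqref{L2loc} and interior Schauder estimates give $\|u^\ac\|_{C^{1,1/2}(|x|\le1/2)}=o(1)$.

Suppose the assertion on supports holds up to some time, and let $|x|\le2d_j$. For $i\ge j$ we have $|K*\omega_i|\le C\Lambda_i\ell_i$. For $i<j$ we have $|\nabla K*\omega_i|\le C\Lambda_i\ell_i^2d_i^{-2}=C\Lambda_i^{-3}$. These fields and $u^\ac$ are odd, so they vanish at the origin. Therefore $|u(x)|=o(1)d_j$, and the assertion follows by continuity.

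Now compare the solution with $\bar U^k$. The quantities $\dv u$ and $\nabla c$ are bounded, and $|\nabla\bar U^k|\le C\Lambda_k$. The $L^2$ estimate for \eqref{sym} gives
\[
\|u(t)-\bar u^k\|_2\le Ce^{C\Lambda_kt}\Big(\sum_{j>k}\Lambda_j\ell_j^2+\int_0^h\|f\|_2\,dt\Big)\le C\ell_k^{2-6C\eta}\le\ell_k\qquad(t\le T_k)\,,
\]
if $\eta$ is small. As $\bar u^k=K*\curl\bar u^k$, \eqref{L2loc} yields $\|u^\ac\|_{L^2(|x|<1)}\le C\ell_k$. Interpolation between $L^2$ and $C^{1,1/2}$ gives \eqref{acest}.
\proofend

\subsection{Interaction Estimates}

When defining quantities attached to an odd level $j$, we first reflect the whole flow in the first coordinate axis. Every level then has profile $+V$ in its own frame. Let $y=(x-x_j)/\ell_j$. On the disc $\mathcal D_j=\{|y|\le\Lambda_j^2/10\}$ write
\[
\omega=\Lambda_j(W+z_j)\,,\qquad u=\Lambda_j\ell_j(V+v_j+w_j)\,,\qquad v_j=K*z_j\,,
\]
with $z_j$ extended by zero. The function $z_j$ has mean zero, is bounded by $C$, and vanishes outside a set of measure at most $C$. Define
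\begin{gather*}
\alpha_j=\|v_j\|_2+\|z_j\|_2\,,\qquad\hat\alpha_j=\min(1,\alpha_j)\,,\qquad\beta_j=\sup_{\mathcal D_j}\big(|w_j|+|\dv w_j|\big)\,,\\
Q_j=2\int(\Lambda_j^2+\zeta)^2(W+z_j)\,dy\,.
\end{gather*}
Thus $\|z_j\|_1\le C\|z_j\|_2\le C\hat\alpha_j$, and $\Lambda_j\ell_j^4Q_j$ is the second complex moment of $\omega_j$ about the origin. Both $\alpha_j$ and $Q_j$ vanish at $t=0$.

The external field splits as $w_j=w_j^\ac+\sum_iw_{ji}$. Here $w_j^\ac$ comes from $u^\ac$, $w_{ji}$ comes from level $i\ne j$, and $w_{jj}$ comes from the twin vortex near $-x_j$.

\begin{lemma}[Interaction Lemma]\label{interact}
On $\mathcal D_j$,
\begin{equation}\label{wji}
\begin{gathered}
|w_{ji}|\le C\Lambda_j\Lambda_i^{-3}\min(1,d_i/d_j)^4\,\hat\alpha_i\,,\qquad|\nabla w_{jj}|\le C\Lambda_j^{-4}\alpha_j\,,\\
|w_j^\ac|+|\dv w_j|\le C\Lambda_j\sup_{|x|\le1/2}|\nabla u^\ac|\,.
\end{gathered}
\end{equation}
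Moreover $w_{j,j+1}=w_j^Q+O(\theta_j^6\hat\alpha_{j+1})$, where
\begin{equation}\label{quad}
|w_j^Q|\le C\Lambda_j^2\kappa_j|Q_{j+1}|\,,\qquad-\Pi\,\PP\big(W(w_j^Q)^\perp\big)=c_*\kappa_jQ_{j+1}\,.
\end{equation}
\end{lemma}

\proofbegin
An undisturbed vortex induces no velocity outside its disc. So $w_{ji}$ is induced by $\omega_i-\omega_i(0)$, whose $L^1$ norm is at most $C\Lambda_i\ell_i^2\hat\alpha_i$. For $i=j$ we use the decay of $K$ and $\nabla K$. For $i<j$, and for $u^\ac$, we use the bound on the gradient and the vanishing at the origin.

For $i>j$ we expand in multipoles about the origin. The moment of order zero vanishes, and the moments of odd order vanish by evenness. The physical velocity is thus at most $C\Lambda_i\ell_i^2\hat\alpha_id_i^2/d_j^3$, which gives \eqref{wji} on division by $\Lambda_j\ell_j$. After removal of the quadrupole term, the bound improves by a factor $(d_i/d_j)^2$.

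Let $w_j^Q$ be the quadrupole term for $i=j+1$. Reflection replaces the second complex moment by minus its conjugate. Hence $w_j^Q=\nabla^\perp\psi$ with
\[
\psi=\frac{\kappa_j\Lambda_j^8}{4\pi}\re\frac{Q_{j+1}}{(\Lambda_j^2+\bar\zeta)^2}\,.
\]
The component of $\psi$ in the mode $e^{-2i\varphi}$ is $\frac3{8\pi}\kappa_jQ_{j+1}\bar\zeta^2$. Since $(w_j^Q)^\perp=-\nabla\psi$, we obtain \eqref{quad}.
\proofend

Identify vectors with complex numbers, and for real $v\in\mathcal H$ put
\[
\mathsf q(v)=4\int\zeta\,(V\curl v+Wv)\,dy=2\int\zeta^2\curl\LL v\,dy\,.
\]
An integration by parts shows that $\mathsf q$ is bounded on $\mathcal H$. By \eqref{nondeg}, $\mathsf q(\re(\mu\phi))=\lambda\mu$ for all complex $\mu$.

\begin{lemma}[Evolution of One Level]\label{evol}
Suppose $j<N$ or $t\ge h$. Drop the index $j$, and put $\partial_\tau=\Lambda^{-1}\partial_t$. Then
\begin{gather}
\partial_\tau v=\LL v-\PP(Ww^\perp)+\mathcal N\,,\qquad\|\mathcal N\|_2\le C(\alpha^{3/2}+\hat\alpha\beta)\,,\label{veq}\\
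\partial_\tau\|z\|_2\le C(\|v\|_2+\beta)\,,\label{zeq}\\
|\partial_\tau Q|\le C(1+\Lambda^2\beta)\,,\label{Qcrude}\\
|\partial_\tau Q-\mathsf q(v)|\le C\big(\alpha^2+\Lambda^{-2}\alpha+\Lambda^2\sup_{\mathcal D_j}|w-w_{jj}|\big)\,.\label{Qfine}
\end{gather}
\end{lemma}

\proofbegin
Equation \eqref{vort} becomes $\partial_\tau z+\dv\big((V+v+w)(W+z)\big)=0$. Convolving with $K$ gives \eqref{veq}, with $\mathcal N=-\PP(z(v+w)^\perp)$. Here we use $\|z\|_4\le C\alpha^{1/2}$ and $\|v\|_4\le C\alpha$. Multiplying the equation by $z$ gives \eqref{zeq}.

Since $K$ is odd, $\int(V+v)(W+z)\,dy=0$. Therefore
\[
\partial_\tau Q=4\int\zeta(V+v)(W+z)\,dy+4\int(\Lambda^2+\zeta)\,w\,(W+z)\,dy\,.
\]
By symmetrization, the first term is the value at $W+z$ of the quadratic form with the bounded kernel $\frac i\pi(\zeta-\zeta')/(\bar\zeta-\bar\zeta')$. It is thus $O(1)$. The form vanishes at $W$, so this term also equals $\mathsf q(v)+O(\|z\|_1^2)$. The second term is $O(\Lambda^2\beta)$. The contribution of $w_{jj}$ to it is $O(\alpha^2+\Lambda^{-2}\alpha)$, by \eqref{wji} and $\int W\,dy=0$.
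\proofend

\subsection{The Cascade Estimate}

Set
\[
\delta=\eta^{1/2}\,,\qquad\nu=1-\frac\eta2\,,\qquad R_k=\sum_{k<i\le N}(d_i/d_k)^4\hat\alpha_i\,.
\]
At all times $R_k\le C\theta_k^4\le\Lambda_k^{-10}$.

\begin{theorem}[Cascade Estimate]\label{cascade}
Let $\eta$ be sufficiently small and $k_0$ sufficiently large. Let $N>k_0$ be even and $\varsigma=1$. For every $k_0\le k\le N$ there are $t_k\in(h,T_k]$ and $\mu_k\in\mathbb C$ with $|\mu_k|=\delta$ such that, for $0\le t\le t_k$ and $s=\Lambda_k(t-t_k)$,
\begin{equation}\label{Hk}
|Q_k-\mu_ke^{\lambda s}|\le\eta^{1/5}\delta e^{\nu s}\,,\qquad\alpha_k\le e^{\nu s}\,,\qquad R_k\le\Lambda_k^{-10}e^{\nu s}\,.
\end{equation}
In particular $|Q_k(t_k)|\ge\delta/2$.
\end{theorem}

\proofbegin
We use downward induction on $k$. Steps 1--5 pass from $k+1$ to $k$, and Step 6 treats $k=N$. We omit the index $k$ and use the time variable $\tau=\Lambda(t-t_{k+1})$. Its initial value is $\tau_0=-\Lambda t_{k+1}$.

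\medskip\noindent{\it Step 1: the incoming signal.}
In \eqref{Hk} for level $k+1$ we have $s=(1+\eta)\tau$, so $e^{\nu s}\le e^{(1+\eta/4)\tau}$ for $\tau\le0$. Evaluating its first inequality at $t=0$ gives $e^{\eta\tau_0}\le\eta^{1/5}$. Hence
\[
A:=c_*\int_{\tau_0}^0e^{-\lambda\tau}Q_{k+1}\,d\tau=\frac{c_*\mu_{k+1}}{\eta\lambda}\big(1+O(\eta^{1/5})\big)\,,
\qquad\int_{\tau_0}^0e^{-\tau}|Q_{k+1}|\,d\tau\le C|A|\,.
\]
Thus $|A|$ is comparable to $\eta^{-1/2}$. This large factor, due to near resonance, will dominate the unknown later motion of level $k+1$.

Put
\[
G(\tau)=|A|\kappa e^\tau\,,\qquad\varpi(\tau)=\min(1,e^{-\tau/4})\,.
\]
Define $\tau_1$ by $G(\tau_1)=\delta$, and set $t_k=t_{k+1}+\tau_1/\Lambda$ and $\mu_k=A\kappa e^{\lambda\tau_1}$. Then $3\eta^2L\le\tau_1\le5\eta^2L$. Also
\[
\Lambda(T_k-T_{k+1})=6\eta^2L\,\frac{1-\eta}{1+\eta}\ge5\eta^2L\,,
\]
so $t_k\le T_k$ and $\tau_1-\tau_0\le6\eta L$. It follows that on $[\tau_0,\tau_1]$
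\begin{equation}\label{Gfacts}
\ell^{1/5}\le\theta^4G\,,\qquad G\le\delta\,,\qquad\varpi G\le\theta^{3/4}\,.
\end{equation}

We prove by continuity that on $[\tau_0,\tau_1]$
\begin{equation}\label{boot}
\alpha\le(C_1+\Lambda^3\varpi)G\,,\qquad X:=\max_{k_0\le j<k}\frac{\alpha_j}{\Lambda_j}\le\theta^3G\,,
\end{equation}
with $X=0$ if $k=k_0$. The constant $C_1\ge1$ is fixed in Step 4, independently of $\eta$. Until then $C$ does not depend on $C_1$. Both left sides vanish at $\tau_0$. Assume \eqref{boot} up to some time; then $\alpha\le1$ for small $\eta$.

\medskip\noindent{\it Step 2: the smaller levels.}
By \eqref{wji}, \eqref{acest} and \eqref{boot},
\[
\beta_{k+1}\le C\Lambda\big(X+\Lambda^{-3}+\ell^{1/5}\big)\le C\Lambda^{-2}\,.
\]
So \eqref{Qcrude} gives $|Q_{k+1}|\le C(1+\tau)$ for $\tau\ge0$. Combining this with the induction hypothesis for $\tau\le0$, we have for both signs of $\tau$
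\begin{equation}\label{small}
\kappa\big(|Q_{k+1}|+\hat\alpha_{k+1}+\Lambda^{10}R_{k+1}\big)\le C\varpi G\,,
\end{equation}
\begin{equation}\label{signal}
\Big|c_*\int_{\tau_0}^\tau e^{-\lambda\tau'}Q_{k+1}\,d\tau'-A\Big|\le C(\eta^{1/2}+\varpi)|A|\,.
\end{equation}
Since $(d_{k+1}/d_k)^4\le C\Lambda^8\kappa$, \eqref{small} also gives
\begin{equation}\label{Rk}
R_k=(d_{k+1}/d_k)^4(\hat\alpha_{k+1}+R_{k+1})\le C\Lambda^8\varpi G\,.
\end{equation}

\medskip\noindent{\it Step 3: the larger levels.}
Let $j<k$. We have $(d_k/d_{k-1})^4\le\theta^{7/2}$. By \eqref{wji}, \eqref{Gfacts}, \eqref{boot} and \eqref{Rk},
\[
\frac{\alpha_j^{3/2}+\beta_j}{\Lambda_j}\le C\Big((\Lambda X)^{1/2}X+X\sum_{i\ge k_0}\Lambda_i^{-2}+\theta^{7/2}(\alpha+R_k)+\ell^{1/5}\Big)=o(1)\,\theta^3G\,.
\]
Duhamel's formula, with \eqref{semigroup}, \eqref{veq} and \eqref{zeq}, gives
\[
\alpha_j(t)\le C\Lambda_j\int_0^te^{\Lambda_j(t-t')}\big(\alpha_j^{3/2}+\beta_j\big)\,dt'\,.
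\]
The function $G$ is a multiple of $e^{\Lambda t}$, and $\Lambda_j/(\Lambda-\Lambda_j)\le1/\eta$. Hence $X=o(1)\theta^3G$, which improves the second bound in \eqref{boot}.

\medskip\noindent{\it Step 4: level $k$.}
Write $w=w_{kk}+w^Q+w'$. The field $w'$ collects the larger levels, the acoustic velocity, the higher multipoles of level $k+1$, and the levels beyond $k+1$. By Lemma \ref{interact} and \eqref{small},
\begin{equation}\label{wk}
\begin{gathered}
|w'|+|\dv w|\le C\big(\Lambda X+\Lambda\ell^{1/5}+\theta^6\hat\alpha_{k+1}+\Lambda^6\kappa R_{k+1}\big)\le C\Lambda^{-4}G\,,\\
|w^Q|\le C\Lambda^2\varpi G\,,\qquad|w_{kk}|\le C\Lambda^{-2}\alpha\,.
\end{gathered}
\end{equation}
By \eqref{Gfacts}, $\varpi G$ is smaller than any fixed negative power of $\Lambda$. Consequently
\begin{equation}\label{Nk}
\beta\le C(\Lambda^{-1}+\Lambda^2\varpi)G\,,\qquad
\|\mathcal N\|_2\le C(\alpha^{3/2}+\Lambda^{-4}\alpha)\le C(C_1G)^{3/2}+C\Lambda^{-1}G\,.
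\end{equation}
A constant external field excites only the modes $e^{\pm i\varphi}$, which $\Pi$ annihilates. Thus $|\Pi\,\PP(Ww_{kk}^\perp)|\le C\Lambda^{-4}\alpha$. Applying $\Pi$ to \eqref{veq} and using \eqref{quad}, we get
\[
\big|(\partial_\tau-\lambda)\Pi(v)-c_*\kappa Q_{k+1}\big|\le C(C_1G)^{3/2}+C\Lambda^{-1}G\,.
\]
We integrate this, using \eqref{signal}, $G^{1/2}\le\eta^{1/4}$ and $(\tau_1-\tau_0)/\Lambda=o(1)$. The result is
\[
|\Pi(v)-A\kappa e^{\lambda\tau}|\le C(C_1^{3/2}\eta^{1/4}+\varpi)G\,.
\]
By \eqref{semigroup}, the norm of $v-\re(\Pi(v)\phi)$ is at most $C\int_{\tau_0}^\tau e^{(\tau-\tau')/2}(\beta+\|\mathcal N\|_2)\,d\tau'$. Both $G$ and $\varpi G$ grow at exponential rate at least $3/4$. So \eqref{Nk} gives
\begin{equation}\label{profile}
\big\|v-\re(A\kappa e^{\lambda\tau}\phi)\big\|_2\le C(C_1^{3/2}\eta^{1/4}+\Lambda^2\varpi)G\,.
\end{equation}
Integrating \eqref{zeq}, we arrive at
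\[
\alpha\le C_2\big(1+C_1^{3/2}\eta^{1/4}+\Lambda^2\varpi\big)G\,,
\]
with $C_2\ge1$ independent of $C_1$ and $\eta$. Choose $C_1=3C_2$, and then $\eta$ so small that $C_1^{3/2}\eta^{1/4}\le1$. For large $k_0$ this improves the first bound in \eqref{boot}. All the estimates above therefore hold on $[\tau_0,\tau_1]$.

\medskip\noindent{\it Step 5: the outgoing signal.}
By \eqref{Qfine}, \eqref{wk} and \eqref{profile},
\[
|\partial_\tau Q_k-\lambda A\kappa e^{\lambda\tau}|\le C(\eta^{1/4}+\Lambda^4\varpi)G\,.
\]
We have $Q_k=0$ at $\tau_0$, and $G(\tau_0)\le\varpi G$. Hence
\begin{equation}\label{out}
|Q_k-A\kappa e^{\lambda\tau}|\le C(\eta^{1/4}+\Lambda^4\varpi)G\,.
\end{equation}
With $s=\tau-\tau_1$ we have $A\kappa e^{\lambda\tau}=\mu_ke^{\lambda s}$, $G=\delta e^s$, and
\[
\varpi e^s\le e^{-\eta\tau_1/2}e^{\nu s}\le\theta^\eta e^{\nu s}\,.
\]
Since $\Lambda^{18}\theta^\eta=o(1)$, the three bounds in \eqref{Hk} follow from \eqref{out}, \eqref{boot} and \eqref{Rk}.

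\medskip\noindent{\it Step 6: the case $k=N$.}
Put $t_{N+1}=h\le T_{N+1}$, so that $\tau_0=-1/\Lambda$. There are no smaller levels. Instead, \eqref{veq} has the additional term $\mathcal F=(\Lambda h)^{-1}\chi(t/h)\PP\tilde g$, supported in $[\tau_0,0]$. Define
\[
A=\kappa^{-1}\int_{\tau_0}^0e^{-\lambda\tau}\Pi(\mathcal F)\,d\tau\,.
\]
By \eqref{gtilde}, $A=\Pi\,\PP g_*+o(1)=\frac{4\pi}3c_*+o(1)$. Define $G$, $\tau_1$, $t_N$ and $\mu_N$ as in Step 1.

In Duhamel's formula the force contributes exactly $A\kappa e^{\lambda\tau}$ to $\Pi(v)$ for $\tau\ge0$, and $O(\kappa)$ for $\tau\le0$. This replaces \eqref{signal}. By \eqref{gtilde}, the force contributes $O(\kappa e^{\tau/2})=O(\varpi G)$ to $\|v-\re(\Pi(v)\phi)\|_2$ and to $\|z\|_2$. It contributes $O(\Lambda^4\kappa)=O(\Lambda^4\varpi G)$ to $Q_N$. Terms of these sizes are already present in Steps 4 and 5, so Steps 3--5 apply and give \eqref{Hk}.
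\proofend

\section{Proof of Theorem \ref{main}}\label{mainproof}

Fix $\eta$ as in Theorem \ref{cascade}. Let $U^{N,\varsigma}(t)$, $0\le t\le1/2$, denote the solution of Lemma \ref{exist} evaluated at time $t+h_N$. It is a smooth solution of the unforced system \eqref{euler}. By \eqref{data} and Lemma \ref{exist},
\[
U^{N,\varsigma}(0)\to\bar U\quad\text{in $H^s$ as $N\to\infty$,}
\]
for every $s<2$ and uniformly in $\varsigma$. By Sobolev embedding, the convergence holds in every $W^{1,q}$ with $q<\infty$.

\begin{lemma}[Compactness]\label{compact}
Every sequence $U^{N,\varsigma_N}$ with $N\to\infty$ has a subsequence that converges in $C([0,\frac12];W^{1,q})$, for every $q<\infty$, to a solution of \eqref{euler} with initial value $\bar U$. The density and pressure converge in $C([0,\frac12];C^1)$.
\end{lemma}

\proofbegin
By \eqref{apriori} and \eqref{sym}, the first derivatives in $x$ and $t$ are bounded in $L^\infty_tL^q_x$. So a subsequence converges uniformly, and its limit solves \eqref{euler}. By \eqref{apriori} and interpolation, $\nabla\sigma$ and $\dv u$ also converge uniformly.

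The quantities $\omega/\rho$ solve the transport equations $D(\omega/\rho)=0$. Their initial values converge in every $L^q$. The velocities and their divergences converge uniformly, and the limit velocity lies in $L^\infty_tW^{1,q}_x$. Under these conditions the stability theorem of DiPerna and Lions \cite[Theorem II.4]{DL} gives convergence of the solutions in $C_tL^q_x$. Hence $\omega$ converges in $C_tL^q_x$, and so does $\nabla u$.
\proofend

We first prove (a)--(c) for the datum $\bar U$. Take the family of all limits given by Lemma \ref{compact}; it has properties (a) and (b). Given $T'\in(0,\frac12]$, choose $k\ge k_0$ with $T_k<T'$. Let $t_k^N$ be the time provided by Theorem \ref{cascade}, and restrict $N$ to a sequence along which $t_k^N-h_N\to t_*\le T_k$.

By Lemma \ref{acoustic}, $Q_k$ is the integral of $\omega$ against a smooth function that does not depend on $N$ or $\varsigma$. Consider $|Q_k|$ for the solution $U^{N,\varsigma}$ at time $t_k^N-h_N$. It is continuous in $\varsigma$, by classical continuous dependence for the system \eqref{sym}, \eqref{force}. It vanishes for $\varsigma=0$, when the solution is steady. It is at least $\delta/2$ for $\varsigma=1$. So for each $\vartheta\in[0,\delta/2]$ there is $\varsigma_N$ for which it equals $\vartheta$. Any limit of $U^{N,\varsigma_N}$ satisfies
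\[
|Q_k(t_*)|=\vartheta\,.
\]
Different values of $\vartheta$ give solutions that differ on $[0,T']$. This proves (c).

It remains to prove density. Smooth data that are constant near the origin are dense in $H^s(\T^2;\mathcal G)$ for $1<s<2$. Indeed, if $U_1$ is smooth and $\psi$ is a cutoff equal to $1$ near the origin, then
\[
\big\|\psi(\cdot/R)\big(U_1-U_1(0)\big)\big\|_{H^s}\le CR^{2-s}\,.
\]
So let $U_1$ be smooth, and constant on $\{|x|\le4R\}$ for some small $R$. The maps
\[
(\rho,u,p)(x,t)\longmapsto\big(m_1\rho,\ m_2u+u_0,\ m_1m_2^2\,p\big)(x-u_0t,\,m_2t)\,,\qquad m_1,m_2>0\,,
\]
preserve \eqref{euler} on $\T^2$. We may therefore assume that the constant is $U_*$.

Let $\tilde U$ be the smooth solution with datum $U_1$, on an interval $[0,T]$ with $T\le R$. By finite speed of propagation, $\tilde U=U_*$ on $\{|x|\le3R\}$. For the same reason, $U^{N,\varsigma}=U_*$ outside $\{|x|\le2R\}$ for $t\le T$, if $k_0$ is large. Hence
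\[
\tilde U+U^{N,\varsigma}-U_*
\]
is a smooth solution of \eqref{euler} on $[0,T]$. Passing to the limits above shows that the datum $U_1+\bar U-U_*$ has properties (a)--(c). By \eqref{data}, this datum tends to $U_1$ in $H^s$ as $k_0\to\infty$.

Let $\mathcal B$ be the set of all data obtained in this way. If $U_1$ is a constant state at rest, the datum is steady. If $U_1$ is isentropic, so are all the solutions constructed. This proves Theorem \ref{main}.

\medskip
To prove Corollary \ref{nomap}, choose $U_0\in\mathcal B\cap\mathcal O$ and two members of its family that differ on an interval $(0,T')$ with $T'\le T$. By (b), each is a limit of classical solutions on $[0,T']$ whose data converge to $U_0$ in $H^s$. If $S$ were continuous at $U_0$, both would coincide with $S(U_0)$ on $(0,T')$, a contradiction.

\section{Conclusions}\label{conc}

Together with \cite{Kato} and \cite{KT}, Corollary \ref{nomap} describes the solution map on both sides of $s=2$. Above this exponent the map is continuous but not uniformly continuous. Below it, no continuous solution map exists.

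\subsection{The Meaning of Discontinuous Dependence}\label{meaning}

The solutions of Theorem \ref{main} are continuous and stay away from vacuum. As uniform limits of smooth solutions, they conserve entropy locally. The corollary assumes only agreement with classical solutions. By weak--strong uniqueness, it therefore applies to any rule that selects among entropy solutions, and to selections among dissipative solutions such as that of \cite{BFH}.

Since $H^s$ embeds in $W^{1,q}$, $C^\alpha$ and $BV\cap L^\infty$ for $s$ close enough to $2$, there is also no continuous solution map on a neighborhood of a constant state in any of these spaces, with $q<\infty$ and $\alpha<1$. In particular, the one-dimensional semigroup for data of small variation has no two-dimensional counterpart.

The regularity cannot be raised to $H^2$. Suppose a solution $U$ is bounded in $H^2$, so that $\|\nabla U\|_q\le Cq$. Let $\mathcal R(t)$ be the relative entropy, with respect to $U$, of an entropy solution with values in a fixed compact subset of $\mathcal G$. The inequality of Dafermos and DiPerna \cite{Daf,DiP} and H\"older's inequality give
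\[
\mathcal R(t)\le\mathcal R(0)+Cq\int_0^t\mathcal R^{1-1/q}\,dt'\,,\qquad\text{hence}\qquad\mathcal R(t)\le\big(\mathcal R(0)^{1/q}+Ct\big)^q\,.
\]
Letting $\mathcal R(0)\to0$ and then $q\to\infty$, as in Yudovich's argument \cite{Yud}, gives uniqueness and stability. Thus no steady flow in $H^2$ can behave like $\bar U$.

Two limits of the result should be noted. First, we do not claim that the nonstationary solutions remain in $H^s$, $s>1$, at positive times. Second, our approximations perturb the data. A diagonal argument shows that any viscous or numerical approximation that converges for smooth solutions can reach every solution in Theorem \ref{main}, from data converging to $U_0$. We do not decide whether the vanishing viscosity limit exists when the datum is held exactly fixed.

\subsection{Vorticity and Sound}

Keyfitz and T\i\u{g}lay \cite{KT} traced nonuniform dependence to the linearly degenerate characteristics. The same characteristics, which carry the vorticity, are responsible here. The genuinely nonlinear acoustic waves could have prevented the construction by steepening into shocks. They do not, because sound crosses a small vortex much faster than the vortex turns. The strain that a sound wave meets is then, to leading order, a derivative along its path. Step 4 in the proof of Theorem \ref{life} expresses this fact in the energy estimate.

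\end{document}
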